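\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm, amsmath, amsfonts, amssymb, mathtools}
\usepackage{url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{question}[theorem]{\bf Question}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MT}{MT}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\Kb}{\overline{K}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\one}{\mathbf{1}}
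\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\tw}[1]{\langle #1 \rangle}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Brown's theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A=\bbF_q[\theta]$. We prove an analogue of Brown's theorem on mixed Tate motives over $\bbZ$: up to powers of the Carlitz period, the $q$-th power of every period of a mixed Tate $t$-motive over $A$ is a linear combination of Thakur's multiple zeta values. A corresponding statement holds at every cyclotomic level. We also classify the uniformizable $t$-motives whose periods are themselves multiple zeta values. They are the mixed Tate $t$-motives over $A$ that satisfy Griffiths transversality in orders less than $q$. Transversality in all orders defines a smaller category, for which we prove an analogue of Borel's rank theorem.

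The main tools are Anderson's log-algebraicity theorem, the Anderson--Brownawell--Papanikolas criterion, and a normal form for mixed Tate $t$-motives obtained by approximating a splitting at infinity.
\end{abstract}

\section{Introduction}
\subsection{Background}

Much of what is known about the multiple zeta values (MZVs)
\[
\zeta(s_1,\ldots,s_r)=\sum_{n_1>\cdots>n_r\ge 1} n_1^{-s_1}\cdots n_r^{-s_r}
\]
comes from the category of mixed Tate motives over $\bbZ$. By Borel's theorem \cite{Borel}, the group $\Ext^1(\bbQ,\bbQ(n))$ in this category has dimension one for odd $n\ge3$ and vanishes otherwise. The unipotent part of the motivic Galois group is free on generators of these weights \cite{DG}, and this explains Zagier's conjectural dimension formula. In 2012, Brown showed that MZVs account for the whole category.

\begin{theorem}[Brown \cite{Brown}]\label{thm_Brown}
Every period of a mixed Tate motive over $\bbZ$ is a $\bbQ[(2\pi\sqrt{-1})^{\pm1}]$-linear combination of MZVs.
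\end{theorem}

Brown deduced this from his proof of the Deligne--Ihara conjecture: the motivic Galois group acts faithfully on the motives that carry the MZVs. The analogous assertion for $\bbZ[\mu_N,1/N]$ and MZVs of level $N$ is true for $N=2,3,4,8$ \cite{Deligne} and false for primes $N\ge5$ \cite{Goncharov}.

Now let $A=\bbF_q[\theta]$ have characteristic $p$, let $A_+$ be its set of monic elements, and put $K=\bbF_q(\theta)$ and $K_\infty=\bbF_q(\!(1/\theta)\!)$. Let $\Ci$ be a completed algebraic closure of $K_\infty$, with $|\theta|=q$. Let $\Kb\subset\Ci$ be the algebraic closure of $K$, and let $\tpi\in\Ci$ be the Carlitz period. For a tuple $\fs=(s_1,\ldots,s_r)$ of positive integers, with $r\ge0$, Thakur \cite{Thakur2004} defined
\[
\zeta_A(\fs)=\sum_{\substack{a_1,\ldots,a_r\in A_+\\ \deg a_1>\cdots>\deg a_r}} a_1^{-s_1}\cdots a_r^{-s_r}\in K_\infty .
\]
Write $\cZ_w$ for the $K$-span of the values of weight $s_1+\cdots+s_r=w$. Then $\cZ=\bigoplus_w\cZ_w$ is a graded algebra \cite{Thakur2010,Chang2014}, and $\tpi^{q-1}\in\cZ_{q-1}$ by a formula of Carlitz. The dimensions, conjectured by Todd, are known.

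\begin{theorem}[Chang--Chen--Mishiba \cite{CCM}, Im--Kim--Le--Ngo Dac--Pham \cite{IKLNP}]\label{thm_dim}
We have
\[
\sum_{w\ge0}(\dim_K\cZ_w)X^w=\frac{1-X^q}{1-X-\cdots-X^q}.
\]
\end{theorem}

Recently Lai \cite{Lai} proved that $\cZ$ is a polynomial algebra and gave explicit generators. Mishiba and Tsui constructed a coaction on $\cZ$; see \cite{Tsui}. The relations among Thakur's MZVs are thus well understood. Their place among all periods is much less clear.

Anderson and Thakur \cite{AT2009} realized each $\zeta_A(\fs)$ as a period of an iterated extension $M_\fs$ of Carlitz twists $\one(n)$, and Joshi \cite{Joshi} studied categories of such iterated extensions. Gazda \cite{Gazda} found the conditions on an extension that give a finitely generated motivic cohomology over $A$. The resulting ranks do not look like Borel's.

\begin{theorem}[Gazda--Maurischat \cite{GM}]\label{thm_GM}
For $n\ge1$, the integral motivic cohomology of $\one(n)$ over $A$ has rank $n-\epsilon_n$, where $\epsilon_n=1$ if $q-1\mid n$ and $\epsilon_n=0$ otherwise.
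\end{theorem}

These ranks are too large to account for Theorem \ref{thm_dim}. Three questions arise. Is there an analogue of Theorem \ref{thm_Brown}? Which $t$-motives have MZVs as their periods? Is there a natural part of motivic cohomology whose rank stays bounded, as anticipated in the introduction of \cite{Gazda}? We answer the first two questions, and the third for Carlitz twists over $A$.

\subsection{Main results}

Let $t$ be a new variable, and put $F=\bbF_q(t)$ and $u=t-\theta$. For a complete field $E\supset K_\infty$, let $\bbT(E)=E\langle t\rangle\otimes_{\bbF_q[t]}F$, where $E\langle t\rangle$ is the Tate algebra, and let $\bbT=\bbT(\Ci)$. The twist $f\mapsto f^{(d)}$ fixes $F$ and raises scalars to the power $q^d$.

Let $\cO$ be either $\Kb$ or the integral closure $\cO_L$ of $A$ in a finite separable extension $L\subset\Kb$ of $K$. A \emph{$t$-motive} over $\cO$ (with rational coefficients) is a finite free $\cO\otimes_{\bbF_q}F$-module $M$ with a map $\tau:M\to M[1/u]$ which, in some basis, has the form
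\[
\tau(y)=\Phi y^{(1)},\qquad \Phi\in\GL_r(\cO[t,1/u]).
\]
Morphisms are linear maps commuting with $\tau$. Two $t$-motives are \emph{isogenous over $\Kb$} if they become isomorphic after extension of scalars to $\Kb(t)$. We call $M$ \emph{uniformizable} if $\Psi^{(-1)}=\Phi\Psi$ for some $\Psi\in\GL_r(\bbT)$. Its \emph{periods} are then the entries of $\Psi|_{t=\theta}$. The Carlitz twist $\one(n)$ is given by $\Phi=u^{-n}$ and has the period $\tpi^n$.

\begin{definition}\label{def_MT}
A $t$-motive $M$ over $\cO_L$ is \emph{mixed Tate} if:
\begin{enumerate}
\item[(i)] it has a finite decreasing filtration $(M^n)_{n\in\bbZ}$ by sub-$t$-motives such that $M^n/M^{n+1}$ is a direct sum of copies of $\one(n)$;
\item[(ii)] the matrices of $\tau$ on $M$ and on $\bigoplus_nM^n/M^{n+1}$ have the same elementary divisors at the prime $u$;
\item[(iii)] for every place $v\mid\infty$ of $L$, the filtration splits over $\bbT(L_v)$, compatibly with $\tau$.
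\end{enumerate}
We write $\MT(\cO_L)$ for this category and $\cP(\cO_L)$ for the $L$-span of all its periods.
\end{definition}

Conditions (ii) and (iii) are Gazda's conditions, called \emph{regulation} and \emph{analytic reduction at $\infty$} in \cite{Gazda}, imposed here on iterated extensions. Their counterparts over number fields hold automatically.

A \emph{level} is a pair $\fn=(N,e)$ with $N\in A_+$ and $e\ge1$. Put $K_\fn=\bbF_{q^e}(\theta,\lambda)$, where $\lambda$ generates the $N$-torsion of the Carlitz module. Every finite abelian extension of $K$ that is tame at $\infty$ lies in some $K_\fn$ \cite{Hayes}. A function $\chi:A_+\to K_\fn$ has level $\fn$ if $\chi(a)$ depends only on $a\bmod N$ and $\deg a\bmod e$. Let $\cZ(\fn)$ be the $K_\fn$-span of the \emph{MZVs of level $\fn$},
\[
\sum_{\substack{a_1,\ldots,a_r\in A_+\\ \deg a_1>\cdots>\deg a_r}}\frac{\chi_1(a_1)\cdots\chi_r(a_r)}{a_1^{s_1}\cdots a_r^{s_r}},\qquad \chi_1,\ldots,\chi_r\text{ of level }\fn .
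\]
Our first result is the analogue of Theorem \ref{thm_Brown}, at all levels.

\begin{theorem}\label{thm_A}
\textup{(a)} We have $\cZ[\tpi^{\pm1}]\subset\cP(A)$, and $z^q\in\cZ[\tpi^{\pm1}]$ for every $z\in\cP(A)$.

\textup{(b)} Let $\fn$ be any level and $L=K_\fn$. Every element of either of the rings $\cP(\cO_L)$ and $\cZ(\fn)[\tpi^{\pm1}]$ has a $p^k$-th power in the other, for some $k\ge0$.
\end{theorem}

In (a), no smaller power of $p$ can replace $q$; see Remark \ref{rmk_sharp}. It follows from (a) that Lai's generators form a transcendence basis of the whole period ring $\cP(A)$.

To say which periods are MZVs, we differentiate with respect to $\theta$. Let $\partial_j$ be the $F$-linear hyperderivatives of $F(\theta)$, defined by $f(\theta+\varepsilon)=\sum_j(\partial_jf)\varepsilon^j$. For a $t$-motive $M$ over $A$, define the \emph{Gauss--Manin operators} on $M\otimes F(\theta)$ by
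\begin{equation}\label{def_nabla}
\nabla_j(y)=\Phi_k\,\partial_j(\Phi_k^{-1}y),\qquad \Phi_k=\Phi\Phi^{(1)}\cdots\Phi^{(k-1)},\qquad q^k>j.
\end{equation}
As $\partial_j$ is $F(\theta^{q^k})$-linear, $\nabla_j$ depends neither on $k$ nor on the basis.

\begin{definition}
Let $m$ be a power of $p$ or $\infty$. We call $M$ \emph{$m$-transversal} if $\nabla_j(y)$ has a pole of order at most $j$ at $u=0$ for all $y\in M$ and all $j<m$. Let $\MT_m(A)\subset\MT(A)$ be the full subcategory of $m$-transversal objects, and $\cP_m$ the $K$-span of their periods.
\end{definition}

This is Griffiths transversality for the filtration $(u^iM)_i$, which induces the Hodge filtration. For $m=p$ it says just that the connection $\nabla_1$ has a logarithmic pole at $u=0$. The definition is modelled on Kisin's monodromy condition in $p$-adic Hodge theory \cite{Kisin}.

\begin{theorem}\label{thm_B}
We have $\cP_q=\cZ[\tpi^{\pm1}]$. Moreover, for any uniformizable $t$-motive $M$ over $\Kb$, the following are equivalent:
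\begin{enumerate}
\item[\textup{(i)}] every period of $M$ is a $\Kb[\tpi^{\pm1}]$-linear combination of Thakur's MZVs;
\item[\textup{(ii)}] $M$ is isogenous over $\Kb$ to a $q$-transversal mixed Tate $t$-motive over $A$.
\end{enumerate}
The objects of $\MT_q(A)$ are exactly the subquotients of direct sums of the $M_\fs\otimes\one(k)$, $k\in\bbZ$.
\end{theorem}

All the categories $\MT_m(A)$ turn out to be neutral Tannakian over $F$. Let $G$ and $G_q$ be the Galois groups of $\MT(A)$ and $\MT_q(A)$. The Deligne--Ihara conjecture then holds in the following form.

\begin{corollary}\label{cor_DI}
The $q$-th power of every regular function on $G$ comes from $G_q$. In particular, for every field $F'\supset F$, the group $G(F')$ acts faithfully on the family of all $M_\fs$.
\end{corollary}

Our last result describes the categories. We use the convention $\lceil n/\infty\rceil=1$.

\begin{theorem}\label{thm_C}
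For every $m$, the category $\MT_m(A)$ is equivalent to the category of finite-dimensional graded modules over a free associative $F$-algebra with
\[
\dim_F\Ext^1_{\MT_m(A)}(\one,\one(n))=\lceil n/m\rceil-\epsilon_n
\]
generators in each degree $n\ge1$. For $m=\infty$, this group vanishes if $q-1\mid n$. Otherwise it is spanned by the extension $M_{(n)}$, which has the period $\zeta_A(n)$. Moreover,
\[
\sum_{w\ge0}\dim_K(\cZ_w\cap\cP_\infty)\,X^w=\frac1{1-X-\cdots-X^{q-1}} .
\]
\end{theorem}

\begin{remark}
The case $m=1$ recovers the ranks of Theorem \ref{thm_GM}, and the case $m=\infty$ is the analogue of Borel's theorem. The case $m=q$ explains Todd's formula in the way that Borel's theorem explains Zagier's, because
\begin{equation}\label{eq_Todd}
\frac{1}{1-X^{q-1}}\cdot\frac{1}{1-\sum_{n\ge1}(\lceil n/q\rceil-\epsilon_n)X^n}=\frac{1-X^q}{1-X-\cdots-X^q}.
\end{equation}
\end{remark}

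So the closest analogue of the classical MZV algebra is the proper subalgebra $\cZ\cap\cP_\infty$ of $\cZ$. We leave the following open.

\begin{question}
Is $\cZ\cap\cP_\infty$ spanned by a natural family of series over $A_+$?
\end{question}

The proofs are organized as follows. In Section \ref{sec_2}, we approximate the splitting at infinity by a polynomial matrix, and so express a $p^k$-th power of any period by multiple polylogarithms. Section \ref{sec_3} compares these with MZVs and proves Theorem \ref{thm_A}; no transcendence theory is needed there. Section \ref{sec_4} gives a normal form over $A$ and shows that periods detect subquotients. Theorems \ref{thm_B} and \ref{thm_C} are proved in Sections \ref{sec_5} and \ref{sec_6}.

\section{Periods of mixed Tate $t$-motives}\label{sec_2}

In this section, $L$ is any finite separable extension of $K$, and $R_L=\cO_L\otimes_{\bbF_q}F$. Note that $R_L/(u)=L$.

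\subsection{Notation}

Put $\ell_d=\prod_{i=1}^d(\theta-\theta^{q^i})$, $\rho=q^{q/(q-1)}$, and
\[
\Omega=(-\theta)^{-q/(q-1)}\prod_{i\ge1}(1-t/\theta^{q^i}).
\]
Then $\Omega^{(-1)}=u\Omega$ and $|\ell_d|=\rho^{q^d-1}$. We normalize $\tpi=1/\Omega|_{t=\theta}$, so that $\Omega^{(d)}|_{t=\theta}=1/(\tpi\ell_d)$. On the disc $|t|\le q$, the function $\Omega^{(d)}$ has constant absolute value $\rho^{-q^d}$. The fixed field of twisting in the fraction field of $\bbT$ is $F$ \cite[Lemma 3.3.2]{Papanikolas}.

\begin{theorem}[{Anderson--Brownawell--Papanikolas \cite[Theorem 3.1.1, Proposition 3.1.3]{ABP}}]\label{thm_ABP}
Let $\Phi$ be a square matrix over $\Kb[t]$ with $\det\Phi\in\Kb^\times u^s$ for some $s\ge0$. Let $\psi$ be a column vector over $\Ci\langle t\rangle$ with $\psi^{(-1)}=\Phi\psi$. Then $\psi$ is entire, and every $\Kb$-linear relation among the entries of $\psi|_{t=\theta}$ is the value at $t=\theta$ of a $\Kb[t]$-linear relation among the entries of $\psi$.
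\end{theorem}

For a uniformizable $t$-motive, this applies to the columns of $c\,\Omega^k\Psi$, for large $k$ and a suitable nonzero $c\in\bbF_q[t]$. Hence $\Psi|_{t=\theta}$ makes sense. The matrix $\Psi$ is unique up to $\GL_r(F)$, and a change of basis $B$ replaces $(\Phi,\Psi)$ by $(B^{-1}\Phi B^{(1)},(B^{(1)})^{-1}\Psi)$. So the span of the periods over the base field is independent of all choices.

Their $\Kb$-span is also an isogeny invariant. Indeed, suppose that $B\Phi'=\Phi B^{(1)}$ with $B\in\GL_r(\Kb(t))$. A pole of $B$ at $t=\alpha\neq\theta$ forces one at $\alpha^{1/q}$. So $B$ has no pole at $\theta^{1/q}$, and $B^{(1)}$ is regular at $\theta$. The same holds for $B^{-1}$.

Let $\|\cdot\|$ be the maximum of the Gauss norms on $\bbT_L=\prod_{v\mid\infty}\bbT(L_v)\supset R_L$. Nonzero elements of $F$ have norm $1$. We extend the norm to $R_L'=\bigcup_k R_L^{(-k)}$ by $\|f^{(-1)}\|=\|f\|^{1/q}$.

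Let $V=\bigoplus_nV_n$ be a finite-dimensional graded $F$-space and $S$ a commutative $F$-algebra. An element $U\in\End(V)\otimes S$ is \emph{unitriangular} if $U=1+\sum_{k\ge1}U_k$, where $U_k$ raises degrees by $k$. For $c\in S^\times$, let $c^\sw$ act on $V_n$ by $c^n$, and put
\[
U\tw c=c^{\sw}Uc^{-\sw}=1+\sum_{k\ge1}c^kU_k .
\]
For unitriangular $U$ over $R_L[1/u]$, let $M(V,U)$ be the module $V\otimes R_L$ with $\Phi=u^{-\sw}U$. It is a $t$-motive, since denominators from $\bbF_q[t]$ can be cleared by rescaling the $V_n$. A unitriangular change of basis $B$ acts by
\begin{equation}\label{eq_gauge}
U\longmapsto B\tw u^{-1}\,U\,B^{(1)} .
\end{equation}

\subsection{Small matrices}

\begin{lemma}\label{lem_tri}
Up to isomorphism, the objects of $\MT(\cO_L)$ are the $M(V,U)$ such that $U$ has entries in $R_L$ and
\begin{equation}\label{eq_P}
U=P\tw u\,(P^{(1)})^{-1}
\end{equation}
for some unitriangular $P$ over $\bbT_L$. In particular, $\MT(\cO_L)$ is closed under direct sums, tensor products and duals.
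\end{lemma}

\begin{proof}
Condition (i) of Definition \ref{def_MT} says that $M\simeq M(V,U)$ with $U$ over $R_L[1/u]$. If $U$ has entries in $R_L$, then (ii) is clear. Conversely, assume (ii), and order a homogeneous basis of $V$ by its degrees $n_1\ge\cdots\ge n_r$. All $i\times i$ minors of $\Phi$ have $u$-adic valuation at least $-(n_1+\cdots+n_i)$. For $j>i$, the minor with rows $1,\ldots,i$ and columns $1,\ldots,i-1,j$ equals $u^{-(n_1+\cdots+n_i)}$ times the $(i,j)$ entry of $U$. So this entry lies in $R_L$. Finally, \eqref{eq_gauge} shows that (iii) is equivalent to \eqref{eq_P}. The last assertion follows by applying the corresponding operations to $U$ and $P$.
\end{proof}

Call a unitriangular $U$ \emph{small} if the entries of $U_k$ have norm $<\rho^k$ for all $k\ge1$. Small matrices form a group.

\begin{lemma}\label{lem_small}
There is an integer $n_L\ge1$, with $n_K=1$, such that the following holds. If $M(V,U)$ is mixed Tate and any two distinct degrees of $V$ differ by at least $n_L$, then $M(V,U)\simeq M(V,U')$ with $U'$ small.
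\end{lemma}

\begin{proof}
Choose an $A$-basis $(\beta_i)$ of $\cO_L$, and let $c=\max_i\|\beta_i\|$. Choose $n_L\ge1$ with $c\le q^{n_L/(q-1)}$. We have $\bbT_L=\bigoplus_i\bbT(K_\infty)\beta_i$. By taking polynomial parts of coefficients, we see that every element of $\bbT(K_\infty)$ is at distance $<1$ from $R_K$. So every element of $\bbT_L$ is at distance $<c$ from $R_L$.

Let $P$ be as in \eqref{eq_P}. The change of basis \eqref{eq_gauge} replaces $P$ by $B^{-1}P$. If $B=1+g$ with $g$ raising degrees by $k$, this subtracts $g$ from $P_k$ and leaves $P_1,\ldots,P_{k-1}$ unchanged. Taking $k=1,2,\ldots$ in turn, we arrange that $\|P_k\|<c$ for all $k\ge1$. Since $P_k=0$ for $0<k<n_L$, we get $\|P_k\|<q^{k/(q-1)}$ for all $k\ge1$. As $\|u\|=q$, both $P\tw u$ and $P^{(1)}$ are now small. Hence so is the right side of \eqref{eq_P}.
\end{proof}

\subsection{Multiple polylogarithms}

A \emph{letter} of weight $n\ge1$ is a pair $x=(f,n)$ with $f\in R_L'$ and $\|f\|<\rho^n$. We also write $f_x$ and $n_x$ for its entries, and we say that $x$ is \emph{over} a subring if $f_x$ lies in that subring. For a word $\bx=(x_1,\ldots,x_r)$ with $x_i=(f_i,n_i)$, put $\wt(\bx)=\sum_i n_i$. Following \cite{AT2009,Chang2014}, define
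\[
\Lambda(\bx)=\sum_{d_1>\cdots>d_r\ge0}\ \prod_{i=1}^r(f_i\Omega^{n_i})^{(d_i)},\qquad
\Li(\bx)=\sum_{d_1>\cdots>d_r\ge0}\ \prod_{i=1}^r\frac{f_i^{(d_i)}|_{t=\theta}}{\ell_{d_i}^{n_i}} .
\]
Both are $1$ for the empty word. After clearing denominators from $\bbF_q[t]$, the first series converges on $|t|\le q$, and its value at $\theta$ is $\tpi^{-\wt(\bx)}\Li(\bx)$. Separating the terms whose last index is zero gives, for any letter $y$,
\begin{equation}\label{eq_rec}
\Lambda(\bx,y)=\Lambda(\bx,y)^{(1)}+f_y\Omega^{n_y}\Lambda(\bx)^{(1)} .
\end{equation}
If $Q$ is a power of $p$, then $\Li(\bx)^Q$ is obtained from $\Li(\bx)$ by replacing each letter $(f,n)$ with $(f^Q,Qn)$.

\begin{lemma}\label{lem_per}
Let $U=1+\sum_xf_x\xi_x$, a finite sum over letters $x$ over $R_L$, where $\xi_x\in\End(V)$ raises degrees by $n_x$. Put $\xi_\bx=\xi_{x_r}\cdots\xi_{x_1}$. Then $M(V,U)$ is mixed Tate, and one can choose $\Psi$ so that
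\begin{equation}\label{eq_per}
\Psi^{(-1)}=(u\Omega)^{-\sw}\sum_\bx\Lambda(\bx)\xi_\bx,\qquad
(U\Psi)|_{t=\theta}=\Big(\sum_\bx\Li(\bx)\,\xi_\bx|_{t=\theta}\Big)\tpi^{\sw}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\sum_\bx\Lambda(\bx)\xi_\bx$. By \eqref{eq_rec}, $\Lambda=U\tw\Omega\Lambda^{(1)}$. Hence $\Psi=\Omega^{-\sw}\Lambda^{(1)}$ satisfies $U\Psi=\Omega^{-\sw}\Lambda$ and $\Phi\Psi=(u\Omega)^{-\sw}\Lambda=\Psi^{(-1)}$. This gives \eqref{eq_per}. The construction works for each $K$-embedding $L\to\Ci$. The matrix $P=\Lambda\tw{(u\Omega)^{-1}}$ satisfies \eqref{eq_P}, and it has entries in the corresponding $\bbT(L_v)$ because $\Omega^{(d)}/\Omega\in\bbT(K_\infty)$.
\end{proof}

Every small $U$ over $R_L$ has the form in Lemma \ref{lem_per}. Given a word $\bx$ over $R_L$, take a basis $y_0,\ldots,y_r$ with $y_i$ of degree $n_1+\cdots+n_i$, and let $U-1$ send $y_{i-1}$ to $f_iy_i$ and $y_r$ to $0$. We denote the resulting object by $M_\bx$. By \eqref{eq_per}, $\Li(\bx)$ lies in the span of its periods.

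For $M=M(V,U)$ and a power $Q$ of $p$, define $M^{[Q]}$ by multiplying the degrees of a homogeneous basis by $Q$ and raising the entries of $U$ to the power $Q$. Do the same to $P$ and $\Psi$. This shows that $M^{[Q]}$ is mixed Tate if $M$ is, and that its periods are the $Q$-th powers of those of $M$. If $Q\ge n_L$, then Lemma \ref{lem_small} applies to $M^{[Q]}$. We obtain the following.

\begin{corollary}\label{cor_L}
Let $\cL$ be the $L[\tpi^{\pm1}]$-span of the $\Li(\bx)$ for all words $\bx$ over $R_L$. Then $\cL\subset\cP(\cO_L)$, and $z^Q\in\cL$ for all $z\in\cP(\cO_L)$ and all powers $Q\ge n_L$ of $p$. For $L=K$ we have $\cL=\cP(A)$.
\end{corollary}

\section{Power sums}\label{sec_3}

In this section, we prove Theorem \ref{thm_A}. Fix a level $\fn=(N,e)$ and put $L=K_\fn$. Then $\cO_L=\bbF_{q^e}[\theta,\lambda]$; this follows from \cite[Proposition 12.9]{Rosen}, since constant field extensions are unramified.

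\subsection{Notation}

We work in the ring of $\Kb$-valued sequences indexed by $d\ge0$. Let $A_{+,d}$ be the set of monic polynomials of degree $d$. For $\chi$ of level $\fn$ and $f\in R_L'$, define
\[
S(\chi;s)(d)=\sum_{a\in A_{+,d}}\frac{\chi(a)}{a^s},\qquad [f]_n(d)=\frac{f^{(d)}|_{t=\theta}}{\ell_d^{\,n}},\qquad (\Sigma g)(d)=\sum_{d'<d}g(d').
\]
Note that $[f]_n[f']_{n'}=[ff']_{n+n'}$.

We recall some formulas of Carlitz; see \cite[Chapter 3]{Goss}. Let $D_0=1$ and $D_i=(\theta^{q^i}-\theta)D_{i-1}^q$. The polynomial
\[
E_d(z)=\sum_{i=0}^d\frac{z^{q^i}}{D_i\ell_{d-i}^{q^i}}
\]
vanishes on the elements of $A$ of degree $<d$ and equals $1$ on $A_{+,d}$. The Carlitz module is given by $C_a(z)=\sum_iE_i(a)z^{q^i}$. Logarithmic differentiation of $1-E_d$ gives
\begin{equation}\label{eq_Carlitz}
\sum_{a\in A_{+,d}}\frac1{a-z}=\frac{\ell_d^{-1}}{1-E_d(z)} .
\end{equation}
Expanding at $z=\infty$ shows that $\sum_{a\in A_{+,d}}a^k=0$ for $0\le k<q^d-1$. Since $E_i(z)/z$ is a polynomial of degree $q^i-1$, we obtain the known identities
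\begin{equation}\label{eq_S1}
\sum_{a\in A_{+,d}}\frac1a=\frac1{\ell_d},\qquad \sum_{a\in A_{+,d}}\frac{C_a(z)}a=\frac{z^{q^d}}{\ell_d}.
\end{equation}

For $a\in K$, let $a(t)\in F$ be its image under $\theta\mapsto t$. Define $g_i,h_s\in F[\theta^q]$ by
\begin{equation}\label{def_h}
g_i=\frac1{D_i(t)}\prod_{j=1}^i(t^{q^i}-\theta^{q^j}),\qquad
\sum_{s\ge1}h_sz^{s-1}=\Big(1-\sum_{i\ge0}g_iz^{q^i}\Big)^{-1}.
\end{equation}
Up to normalization, the $h_s$ are the Anderson--Thakur polynomials \cite{AT1990}. We have $\|g_i\|=\rho^{q^i-1}$, and so $\|h_s\|\le\rho^{s-1}$. Direct substitution gives
\begin{equation}\label{eq_Ed}
E_d(z)=\sum_{i\ge0}[g_i]_{q^i}(d)\,z^{q^i}.
\end{equation}
By \eqref{eq_Carlitz}, $S(1;s)=[h_s]_s$. Therefore, as in \cite{AT2009},
\begin{equation}\label{eq_AT}
\zeta_A(\fs)=\Li\big((h_{s_1},s_1),\ldots,(h_{s_r},s_r)\big).
\end{equation}
In our conventions, the Anderson--Thakur motive $M_\fs$ is the object $M_\bx$ attached to this word.

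\subsection{From polylogarithms to MZVs}

Let $\cH_0=L$ be the space of constant sequences. For $w\ge1$, define $L$-spaces
\[
\cD_w=\sum_{s=1}^w\sum_\chi S(\chi;s)\,\cH_{w-s},\qquad \cH_w=\Sigma\cD_w .
\]
The sum of all terms of a sequence in $\cD_w$ is an $L$-linear combination of MZVs of level $\fn$ and weight $w$. The next lemma is Thakur's product formula \cite{Thakur2010} at level $\fn$, and we prove it by partial fractions as in \cite{Chen}. It shows in particular that $\cZ(\fn)$ is a ring.

\begin{lemma}\label{lem_prod}
For $w,w'\ge1$, the products $\cD_w\cH_{w'}$ and $\cD_w\cD_{w'}$ lie in $\cD_{w+w'}$, and $\cH_w\cH_{w'}\subset\cH_{w+w'}$.
\end{lemma}

\begin{proof}
We first show that $S(\chi;s)S(\chi';s')\in\cD_{s+s'}$. We may assume that $\chi,\chi'$ are the indicator functions of classes $(b,i),(b',i')\in A/N\times\bbZ/e$. The product vanishes unless $i=i'$. In that case, expand it as a sum over pairs $(a,a')$. The pairs with $a=a'$ give $S(\chi\chi';s+s')$. For $a\ne a'$, we write $a^{-s}a'^{-s'}$ as a fixed $\bbF_p$-linear combination of the terms $a^{-j}(a-a')^{-k}$ and $a'^{-j}(a-a')^{-k}$, with $j,k\ge1$ and $j+k=s+s'$. When one of $a,a'$ is fixed, $a-a'$ runs over all nonzero polynomials of degree $<d$ congruent to $b-b'$. The sum of their $(-k)$-th powers is $(\Sigma S(\chi'';k))(d)$, where $\chi''(a)$ is the sum of $c^{-k}$ over those $c\in\bbF_q^\times$ with $ca\equiv b-b'$. This proves the claim.

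Now use induction on $w+w'$. The first inclusion follows from the third in smaller weights. The second follows from the claim, the first, and the third in smaller weights. The third follows from the first two and the identity $\Sigma g\cdot\Sigma g'=\Sigma(g\,\Sigma g'+g'\,\Sigma g+gg')$.
\end{proof}

\begin{lemma}\label{lem_mono}
Let $c\in\bbF_{q^e}$, $j,k\ge0$ and $n>(q-1)k+j$. Then $[c\lambda^ju^{qk}]_n\in\cD_n$.
\end{lemma}

\begin{proof}
The functions $a\mapsto c^{q^{\deg a}}$ and $a\mapsto C_a(\lambda)$ have level $\fn$. So $[1]_1$, $[c]_1$ and $[\lambda]_1$ lie in $\cD_1$, by \eqref{eq_S1}. Next, we have the identity behind Thakur's fundamental relation \cite{Thakur2009}:
\[
[u^q]_{q-1}=\ell_1\,\Sigma[1]_{q-1}.
\]
Indeed, the left side vanishes at $d=0$, and its increment from $d$ to $d+1$ is
\[
\frac{(\theta-\theta^{q^{d+1}})-(\theta^q-\theta^{q^{d+1}})}{\ell_d^{\,q-1}}=\frac{\ell_1}{\ell_d^{\,q-1}} .
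\]
Thus $[u^q]_{q-1}\in\cH_{q-1}$. Now apply Lemma \ref{lem_prod} to the product
\[
[c\lambda^ju^{qk}]_n=[c]_1\,[\lambda]_1^j\,[u^q]_{q-1}^k\,[1]_1^{\,n-1-j-(q-1)k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_LtoZ}
\textup{(a)} If $\bx$ is a word over $F[\theta^q]$, then $\Li(\bx)\in\cZ_{\wt(\bx)}$.

\textup{(b)} If $\bx$ is a word over $R_L$, then $\Li(\bx)^Q\in\cZ(\fn)$ for all large powers $Q$ of $p$.
\end{lemma}

\begin{proof}
The number $\Li(\bx)$ is the sum of the sequence $[f_1]_{n_1}\Sigma([f_2]_{n_2}\Sigma(\cdots))$. By Lemma \ref{lem_prod}, this sequence lies in $\cD_{\wt(\bx)}$ as soon as $[f_i]_{n_i}\in\cD_{n_i}$ for every $i$. So it suffices to consider one letter $(f,n)$.

(a) Take $\fn=(1,1)$. Since $F[\theta^q]=F[u^q]$ and $\|f\|<\rho^n$, the polynomial $f$ is an $F$-linear combination of powers $u^{qk}$ with $(q-1)k<n$. Lemma \ref{lem_mono} applies.

(b) Let $(c_i)$ be an $\bbF_q$-basis of $\bbF_{q^e}$, and let $\varphi=[K(\lambda):K]$. The $c_i\lambda^j$ with $0\le j<\varphi$ form an $A$-basis of $\cO_L$. Write $f^Q=\sum_{i,j}f_{ij}c_i\lambda^j$ with $f_{ij}\in F[\theta]$. All norms on $L\otimes_KK_\infty$ are equivalent, so $\|f_{ij}\|\le c'\|f\|^Q$ with $c'$ depending only on $L$. Because the inequality $\|f\|<\rho^n$ is strict, we get $\|f_{ij}\|<\rho^{nQ-\varphi}$ for large $Q$. Then $f_{ij}^q$ is an $F$-linear combination of powers $u^{qk}$ with $(q-1)k<q(nQ-\varphi)$. Hence $f^{qQ}$ is an $F$-linear combination of terms $c_i^q\lambda^{qj}u^{qk}$ with $(q-1)k+qj<qQn$. By Lemma \ref{lem_mono}, $[f^{qQ}]_{qQn}\in\cD_{qQn}$.
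\end{proof}

\subsection{From MZVs to polylogarithms}

For certain Dirichlet characters, Gezmi\c{s} \cite{Gezmis} expressed multiple $L$-values by polylogarithms. We need all functions of level $\fn$, with control at every infinite place, and we use the following theorem.

\begin{theorem}[{Anderson \cite[Theorem 3]{Anderson1996}}]\label{thm_And}
For each $j\ge0$ there are $b_0,b_1,\ldots\in A[z]$, almost all zero, such that
\[
\sum_{a\in A_{+,d}}\frac{C_a(z)^j}{a}=\sum_{i=0}^d\frac{b_i(z)^{q^{d-i}}}{\ell_{d-i}}\qquad(d\ge0).
\]
\end{theorem}

This is the log-algebraicity theorem, written coefficient by coefficient.

\begin{lemma}\label{lem_ZtoL}
Every MZV of level $\fn$ is an $L$-linear combination of numbers $\Li(\bx)$, where the $\bx$ are words over $R_L'$.
\end{lemma}

\begin{proof}
For $n\ge1$, let $\cG_n$ be the $L$-span of the $[f]_n$ with $f\in R_L'$ and $\|f\|\le\rho^n$. Define $\cG_n^\circ$ in the same way with $\|f\|<\rho^n$. Then $\cG_n^\circ\cG_{n'}\subset\cG^\circ_{n+n'}$, and it suffices to prove that $S(\chi;s)\in\cG_s^\circ$. Let $\sB$ be the shift given by $(\sB g)(d)=g(d-1)$ and $(\sB g)(0)=0$. We have
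\[
\sB[f]_n=[u^nf^{(-1)}]_n .
\]
Since $q\rho^{1/q}=\rho$, the shift preserves $\cG_n$.

First let $s=1$. The functions $\chi(a)=c^{q^{\deg a}}C_a(\lambda)^j$, with $c\in\bbF_{q^e}$ and $j\ge0$, include $1$, are closed under products, and separate the points of $A/N\times\bbZ/e$. So they span all functions of level $\fn$, and we may assume that $\chi$ is one of them. By Theorem \ref{thm_And},
\[
S(\chi;1)=\sum_i\sB^i[c^{q^i}b_i(\lambda)]_1=[f]_1
\]
for some $f\in R_L'$ that is a polynomial in $t$. Fix $v\mid\infty$. For large $d$, one monomial of $f$ dominates in $f^{(d)}|_{t=\theta}$, namely the one of highest degree among those whose coefficient has maximal absolute value. Hence
\[
\big|[f]_1(d)\big|_v\ge\|f\|_v^{q^d}/\rho^{q^d-1}.
\]
But $|S(\chi;1)(d)|_v\to0$, so $\|f\|_v<\rho$. Thus $S(\chi;1)\in\cG_1^\circ$.

For general $s$, we may take $\chi$ to be the indicator function of a class. Put $y=S(\chi;1)$, and let $e_d(z)=z\prod_b(1-z/b)$, where $b$ runs over the nonzero multiples of $N$ of degree $<d$. The support of $\chi$ in $A_{+,d}$ is empty or a coset of the kernel of the additive polynomial $e_d$. In either case,
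\[
\sum_{s\ge1}S(\chi;s)(d)\,z^{s-1}=\sum_{a\in A_{+,d}}\frac{\chi(a)}{a-z}=\frac{y(d)}{1-y(d)e_d(z)} .
\]
Let $\nu=\deg N$. We have $e_d(z)=N\ell_{d-\nu}E_{d-\nu}(z/N)$ for $d\ge\nu$, and $e_d(z)=z$ otherwise. By \eqref{eq_Ed}, for $i\ge1$ the coefficients of $z^{q^i}$ in the $e_d$ form the sequence $N^{1-q^i}\sB^\nu[g_i]_{q^i-1}\in\cG_{q^i-1}$. Expanding the geometric series gives $S(\chi;s)\in\cG_s^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
(a) By Corollary \ref{cor_L}, $\cP(A)=\cL$, and this contains $\cZ[\tpi^{\pm1}]$ by \eqref{eq_AT}. If $(f,n)$ is a letter over $F[\theta]$, then $(f^q,qn)$ is a letter over $F[\theta^q]$. So the second assertion follows from Lemma \ref{lem_LtoZ}(a).

(b) By Corollary \ref{cor_L} and Lemma \ref{lem_LtoZ}(b), each element of $\cP(\cO_L)$ has a $p^k$-th power in $\cZ(\fn)[\tpi^{\pm1}]$. Conversely, each element of $R_L'$ has a $p^k$-th power in $R_L$. So by Lemma \ref{lem_ZtoL}, each element of $\cZ(\fn)[\tpi^{\pm1}]$ has a $p^k$-th power in $\cL\subset\cP(\cO_L)$.
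\end{proof}

\section{The structure of $\MT(A)$}\label{sec_4}

From now on, $L=K$ and $R=F[\theta]$. For $f\in R$, $\deg f$ is the degree in $\theta$, so that $\|f\|=q^{\deg f}$. We write $R_{<n}$ for the polynomials of degree $<n$. In this section, we classify the objects of $\MT(A)$ and determine all linear relations among their periods.

\subsection{A normal form}

For $n\in\bbZ$ and $g\in\Kb(t)$, put $\delta_ng=u^ng-g^{(1)}$. Comparing degrees in $t$ shows that $\delta_n$ is injective for $n\ne0$. The following computation is essentially the one behind Theorem \ref{thm_GM}. Let $n\ge1$ and $0\ne g\in R$.
\begin{itemize}
\item If $\deg g<n/(q-1)$, then $\deg\delta_ng=n+\deg g$.
\item If $\deg g>n/(q-1)$, then $\deg\delta_ng=q\deg g>n$.
\item If $\deg g=n/(q-1)$, then the leading terms cancel and $\deg\delta_ng<nq/(q-1)$.
\end{itemize}
By the first case, every polynomial of degree $<nq/(q-1)$ can be moved into $R_{<n}$ by subtracting some $\delta_ng$ with $\deg g<n/(q-1)$. Together, the three cases show that $R_{<n}\cap\delta_nR$ has dimension $\epsilon_n$.

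If $\delta_ng\in R_{<n}$, then $\delta_ng$ is the remainder of $-g^{(1)}\in F[u^q]$ modulo $u^n$, so it lies in $F[u^q]$. When $q-1\mid n$, choose $j_n$ such that $u^{j_n}$ occurs in a generator of $R_{<n}\cap\delta_nR$. Then $q\mid j_n$. Define two sets of letters:
\[
\cX=\{(u^j,n):0\le j<n\}\setminus\{(u^{j_n},n):q-1\mid n\},\qquad \cX_q=\{(u^j,n)\in\cX: q\mid j\}.
\]
Let $J_n$ be the $F$-span of the $u^j$ with $(u^j,n)\in\cX$. Thus $R_{<n}=J_n\oplus(R_{<n}\cap\delta_nR)$.

Let $\cA$ be the free associative $F$-algebra on symbols $\xi_x$ $(x\in\cX)$, where $\xi_x$ has degree $n_x$. For a finite-dimensional graded $\cA$-module $V$, put
\[
M(V)=M\Big(V,\,1+\sum_{x\in\cX}f_x\xi_x\Big)\in\MT(A).
\]

\begin{lemma}\label{lem_normal}
Every object of $\MT(A)$ is isomorphic to some $M(V)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_small}, we may start from $M(V,U)$ with $U$ small. Suppose that $U_k$ has entries in $J_k$ for all $k<n$. Choose $g$ raising degrees by $n$, with entries of degree at most $n/(q-1)$, such that $U_n-\delta_ng$ has entries in $J_n$. The change of basis $B=1+g$ replaces $U_n$ by $U_n-\delta_ng$ and keeps $U_k$ for $k<n$. The new matrix is
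\[
\big(B\tw u^{-1}\,U\,B\tw u\big)\big(1-B\tw u^{-1}\delta_ng\big).
\]
Both factors are small, because $\|u^ng\|\le\rho^n$ and $\|\delta_ng\|<\rho^n$. The lemma follows by induction on $n$.
\end{proof}

\subsection{Linear independence}

The next theorem is proved by the usual method based on Theorem \ref{thm_ABP}; compare \cite{Chang2014,CCM}.

\begin{theorem}\label{thm_indep}
Let $k$ range over $\bbZ$ and $\bx$ over the words in $\cX$. The functions $\Omega^k\Lambda(\bx)$ are linearly independent over $\Kb(t)$, and the numbers $\tpi^k\Li(\bx)$ are linearly independent over $\Kb$.
\end{theorem}

\begin{proof}
First, we claim that
\begin{equation}\label{eq_J}
J_n\cap\delta_n\Kb(t)=0\qquad(n\ge1).
\end{equation}
Let $u^ng=g^{(1)}+f$ with $f\in J_n$ and $g\in\Kb(t)$. As $\delta_n$ is injective, $g$ is fixed by $\operatorname{Aut}(\Kb/K)$. So $g^{(i)}\in K(t)$ for large $i$, and twists of the equation give $g\in K(t)=F(\theta)$ by descending induction on $i$. Let $b\in F[\theta]$ be the denominator of $g$. The denominator of $g^{(1)}$ is $b^{(1)}$, and it divides $b$. So $g\in R$, and $f\in J_n\cap\delta_nR=0$.

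The entire function $\Omega$ has infinitely many zeros, so it is transcendental over $\Kb(t)$. Twisting is an automorphism of the field $\Kb(t)(\Omega)$. An element $c$ of this field has a formal Laurent expansion $c=\sum_nc_n(u\Omega)^n$ with $c_n\in\Kb(t)$, and
\begin{equation}\label{eq_Laurent}
c-c^{(1)}=\sum_n(\delta_nc_n)\,\Omega^n .
\end{equation}

Suppose that $\sum_\bx c_\bx\Lambda(\bx)=0$ is a nontrivial relation over $\Kb(t)(\Omega)$. Choose it so that the greatest length $r$ of a word in it is minimal, and then so that the number of words of length $r$ is minimal. Then $r\ge1$, and we may assume that one word of length $r$ has coefficient $1$. Substitute \eqref{eq_rec} into the relation and subtract the twist of the relation. We get
\[
\sum_\bx\Big(c_\bx-c_\bx^{(1)}+\sum_{y\in\cX}c_{(\bx,y)}f_y\Omega^{n_y}\Big)\Lambda(\bx)^{(1)}=0 .
\]
After untwisting, this is a relation with fewer words of length $r$ and no longer words. So all its coefficients vanish. For $\bx$ of length $r$, this gives $c_\bx\in F$. For $\bx$ of length $r-1$, \eqref{eq_J} and \eqref{eq_Laurent} then give $c_{(\bx,y)}=0$ for all $y$. This is a contradiction, and the first assertion follows.

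Finally, fix $w$, and let $\psi$ be the vector of the $\Omega^k\Lambda(\bx)$ with $k\ge0$ and $k+\wt(\bx)\le w$. By \eqref{eq_rec},
\[
\big(\Omega^k\Lambda(\bx,y)\big)^{(-1)}=u^k\,\Omega^k\Lambda(\bx,y)+f_y^{(-1)}u^{k+n_y}\,\Omega^{k+n_y}\Lambda(\bx).
\]
So $\psi^{(-1)}=\Phi\psi$ for a triangular matrix $\Phi$ over $\Kb[t]$ with powers of $u$ on the diagonal. By Theorem \ref{thm_ABP}, the values $\tpi^{-k-\wt(\bx)}\Li(\bx)$ are linearly independent over $\Kb$. Any relation among the $\tpi^k\Li(\bx)$ can be brought into this range by dividing by a power of $\tpi$ and taking $w$ large.
\end{proof}

\subsection{Subquotients}

For a $t$-motive $M$, let $\overline M$ be its extension of scalars to $\Kb(t)$. The map $\tau$ extends to a semilinear bijection of $\overline M$.

\begin{lemma}\label{lem_sub}
Every $\tau$-stable subspace $W$ of $\overline{M(V)}$ equals $V'\otimes\Kb(t)$ for a graded $\cA$-submodule $V'\subset V$.
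\end{lemma}

\begin{proof}
Let $\mathbb L$ be the fraction field of $\bbT$, and let $Y=\Psi^{(-1)}$ be as in \eqref{eq_per}. Since $Y^{-1}\tau(y)=(Y^{-1}y)^{(1)}$, the space $Y^{-1}(W\otimes\mathbb L)$ is stable under twisting. Its reduced echelon basis is therefore fixed by twisting. So this space is $V'\otimes\mathbb L$ for an $F$-subspace $V'\subset V$, and $\dim V'=\dim W$.

Let $\phi$ be a $\Kb(t)$-linear form vanishing on $W$, and let $y=\sum_ny_n\in V'$ with $y_n\in V_n$. Then
\[
0=\phi(Yy)=\sum_{n,\bx}(u\Omega)^{-n-\wt(\bx)}\Lambda(\bx)\,\phi(\xi_\bx y_n).
\]
By Theorem \ref{thm_indep}, every $\phi(\xi_\bx y_n)$ is zero. Hence $W$ contains the smallest graded submodule $V''$ that contains $V'$. Comparing dimensions gives $V''=V'$ and $W=V'\otimes\Kb(t)$.
\end{proof}

\begin{corollary}\label{cor_equiv}
The functor $V\mapsto M(V)$ is an equivalence from finite-dimensional graded $\cA$-modules to $\MT(A)$. Objects of $\MT(A)$ that are isogenous over $\Kb$ are isomorphic. The category $\MT(A)$ is neutral Tannakian over $F$.
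\end{corollary}

\begin{proof}
Apply Lemma \ref{lem_sub} to the graph of a $\tau$-equivariant map $\overline{M(V)}\to\overline{M(V')}$. It shows that the map comes from a graded $\cA$-linear map $V\to V'$. With Lemma \ref{lem_normal}, this proves the first two assertions. So $\MT(A)$ is abelian, and morphisms respect the filtrations. It has tensor products and duals by Lemma \ref{lem_tri}. The functor $M\mapsto\bigoplus_n\operatorname{Hom}(\one(n),M^n/M^{n+1})$ sends $M(V)$ to $V$, so it is an exact faithful tensor functor.
\end{proof}

\begin{lemma}\label{lem_detect}
Let $M$ be a uniformizable $t$-motive over $\Kb$, and let $M'\in\MT(A)$. Suppose that the periods of $M$ lie in the $\Kb$-span of those of $M'$. Then $M$ is isogenous over $\Kb$ to a subquotient, in $\MT(A)$, of a direct sum of copies of $M'$.
\end{lemma}

\begin{proof}
Let $\psi$ and $\psi'$ be the vectors of all entries of $\Psi$ and $\Psi'$. Multiply both by a common factor $c\,\Omega^k$, and apply Theorem \ref{thm_ABP} to their concatenation. Lifting the expression of each period of $M$, we get $B\psi=B'\psi'$ with matrices $B,B'$ over $\Kb[t]$ and $B|_{t=\theta}=1$. So $B$ is invertible over $\Kb(t)$, and the entries of $\Psi$ lie in the $\Kb(t)$-span of those of $\Psi'$.

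Put $Y=\Psi^{(-1)}$ and $Y'=\Psi'^{(-1)}$. We can now write $Y=\sum_{i=1}^sB_iY'N_i$, with matrices $B_i$ over $\Kb(t)$ and $N_i$ over $\bbF_q$. Stack $Y,Y'N_1,\ldots,Y'N_s$ into one matrix. Its columns are $\tau$-invariant vectors of $(\overline M\oplus\overline{M'}{}^{\oplus s})\otimes\mathbb L$. Let $W$ be the smallest $\Kb(t)$-subspace such that $W\otimes\mathbb L$ contains them. The space $\tau(W)$ has the same property and the same dimension, so $\tau(W)=W$.

The projection $W\to\overline{M'}{}^{\oplus s}$ is injective, since $W$ lies in the graph of $(B_1,\ldots,B_s)$. The projection $W\to\overline M$ is surjective, since $Y$ is invertible. Now apply Lemma \ref{lem_sub} to the image of $W$ in $\overline{M'}{}^{\oplus s}$ and to the image of $\ker(W\to\overline M)$.
\end{proof}

\section{Transversality}\label{sec_5}

In this section, we prove Theorem \ref{thm_B} and Corollary \ref{cor_DI}.

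Let $m$ be a finite power of $p$. Embed $F(\theta)$ in $F(\!(u)\!)$ by $\theta=t-u$. Let $\gamma$ be the automorphism $u\mapsto(1-\varepsilon)u$ of $F(\!(u)\!)[\varepsilon]/(\varepsilon^m)$; it sends $\theta$ to $\theta+u\varepsilon$. We have $(1-\varepsilon)^j=1$ if and only if $m\mid j$. So the elements of $F(\!(u)\!)$ fixed by $\gamma$ are those of $F(\!(u^m)\!)$.

Put $\cO_\varepsilon=F[\![u]\!][\varepsilon]/(\varepsilon^m)$. Among the unitriangular matrices $U$ over $\cO_\varepsilon$, define
\begin{align*}
\cU^+&=\{U: u^n\text{ divides }U_n\text{ for all }n\ge1\},\\
\cU^-&=\{U: U_n\text{ is a polynomial in $u$ of degree }<n\text{ for all }n\ge1\}.
\end{align*}
These are groups stable under $\gamma$, and $\cU^+\cap\cU^-=\{1\}$.

\begin{lemma}\label{lem_crit}
Let $k\ge1$ and $q^k\ge m$. A $t$-motive over $A$ is $m$-transversal if and only if $\Phi_k\gamma(\Phi_k)^{-1}$ has entries in $\cO_\varepsilon$. In particular, an object $M(V,U)$ of $\MT(A)$ is $q$-transversal if and only if $U\gamma(U)^{-1}\in\cU^+$, where $\gamma$ is formed with $m=q$.
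\end{lemma}

\begin{proof}
By \eqref{def_nabla}, $\sum_{j<m}\varepsilon^ju^j\nabla_j(y)=\Phi_k\gamma(\Phi_k)^{-1}\gamma(y)$. This gives the first assertion. For the second, take $k=1$ and note that
\[
\Phi\gamma(\Phi)^{-1}=\big(U\gamma(U)^{-1}\big)\tw{u^{-1}}\,(1-\varepsilon)^\sw.\qedhere
\]
\end{proof}

The matrix $\Phi_k\gamma(\Phi_k)^{-1}$ is congruent to $1$ modulo $\varepsilon$, so its inverse is integral whenever it is. The criterion is thus preserved by direct sums, tensor products, duals and subquotients, and it holds for $\one(n)$. Hence every $\MT_m(A)$, including $\MT_\infty(A)=\bigcap_m\MT_m(A)$, is a Tannakian subcategory of $\MT(A)$ containing the $\one(n)$.

\begin{lemma}\label{lem_q}
The object $M(V)$ is $q$-transversal if and only if $\xi_xV=0$ for all $x\in\cX\setminus\cX_q$.
\end{lemma}

\begin{proof}
The matrix $U=1+\sum_xf_x\xi_x$ lies in $\cU^-$, and hence so does $U\gamma(U)^{-1}$. The latter lies in $\cU^+$ if and only if $\gamma(U)=U$, that is, if and only if $U$ has entries in $F[u^q]$.
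\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
By Lemmas \ref{lem_normal}, \ref{lem_q} and \ref{lem_per}, the space $\cP_q$ is spanned over $K[\tpi^{\pm1}]$ by the $\Li(\bx)$ with $\bx$ a word in $\cX_q$. These lie in $\cZ$ by Lemma \ref{lem_LtoZ}(a). Conversely, the matrix $U$ of $M_\fs$ has entries in $F[\theta^q]$, so $M_\fs$ is $q$-transversal by Lemma \ref{lem_crit}. With \eqref{eq_AT}, this proves $\cP_q=\cZ[\tpi^{\pm1}]$.

It follows that (ii) implies (i), since the $\Kb$-span of the periods is an isogeny invariant. Now assume (i). Then Lemma \ref{lem_detect} applies, with $M'$ a finite direct sum of objects $M_\fs\otimes\one(k)$. So $M$ is isogenous to a subquotient of such a sum, and this subquotient lies in $\MT_q(A)$. This proves (ii). Applying the same argument to an object of $\MT_q(A)$, and using Corollary \ref{cor_equiv}, we obtain the last assertion.
\end{proof}

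\begin{proof}[Proof of Corollary \ref{cor_DI}]
Let $M=M(V,U)\in\MT(A)$. The $q$-th powers of the entries of $U$ lie in $F[\theta^q]$, so $M^{[q]}$ is $q$-transversal. It is also the subobject of $\operatorname{Sym}^qM$ spanned by the $q$-th powers of the basis vectors. Its matrix coefficients on $G$ are therefore the $q$-th powers of those of $M$. Matrix coefficients span the coordinate ring of $G$, so the first assertion follows. Hence $G(F')\to G_q(F')$ is injective. Finally, $\one(1)$ is a subobject of $M_{(1)}$, so the $M_\fs$ generate $\MT_q(A)$ as a Tannakian category by Theorem \ref{thm_B}.
\end{proof}

\begin{remark}\label{rmk_sharp}
Let $z=\Li((u,2))=\sum_{d\ge0}(\theta-\theta^{q^d})/\ell_d^2\in\cP(A)$. If $Q<q$ is a power of $p$, then $(u^Q,2Q)\in\cX\setminus\cX_q$. By Theorem \ref{thm_indep}, $z^Q\notin\cP_q=\cZ[\tpi^{\pm1}]$, whereas $z^q\in\cZ_{2q}$. So the exponent in Theorem \ref{thm_A}(a) is optimal.
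\end{remark}

\section{An analogue of Borel's theorem}\label{sec_6}

In this section, we treat transversality of arbitrary order and prove Theorem \ref{thm_C}.

\subsection{The equations for transversality}

We replace $\Omega^{(d)}$ by a formal counterpart with coefficients in $F$. For $d\ge0$, put
\[
\omega_d=\frac1{\ell_d(t)}\prod_{i>d}\Big(1+\frac{u^{q^i}}{t-t^{q^i}}\Big)\in F[\![u^{q^{d+1}}]\!]^\times .
\]
Since $u^{(d)}=t-t^{q^d}+u^{q^d}$, we have $\omega_{d-1}=u^{(d)}\omega_d$ for $d\ge1$.

Fix a finite $m$, and fix $k\ge1$ with $q^k\ge m$. For $M(V,U)\in\MT(A)$, put
\[
\Theta=U\tw{\omega_0}\,U^{(1)}\tw{\omega_1}\cdots U^{(k-1)}\tw{\omega_{k-1}} .
\]
There is a unique factorization $\Theta=\Theta^+\Theta^-$ over $F[\![u]\!]$ with $\Theta^\pm\in\cU^\pm$. Indeed, the equations $\Theta_n^++\Theta_n^-=\Theta_n-\sum_{0<i<n}\Theta_i^+\Theta^-_{n-i}$ determine both factors degree by degree.

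\begin{lemma}\label{lem_Theta}
The object $M(V,U)$ is $m$-transversal if and only if $\Theta^-$ has entries in $F[u^m]$.
\end{lemma}

\begin{proof}
We have $\Phi_k=(u\omega_0)^{-\sw}\,\Theta\,\omega_{k-1}^{\sw}$, and $\gamma$ fixes $\omega_{k-1}$. So the criterion of Lemma \ref{lem_crit} reads $\Theta\gamma(\Theta)^{-1}\in\cU^+$. This is equivalent to $\Theta^-\gamma(\Theta^-)^{-1}\in\cU^+\cap\cU^-=\{1\}$.
\end{proof}

The linear part of this condition is given by the $F$-linear maps
\[
\mu_n:R\longrightarrow F[u]/(u^n),\qquad \mu_n(f)=\sum_{d=0}^{k-1}f^{(d)}\omega_d^n .
\]

\begin{lemma}\label{lem_mu}
The map $J_n\to F[u]/(u^nF[u]+F[u^m])$ induced by $\mu_n$ is surjective.
\end{lemma}

\begin{proof}
We first show that $\mu_n$ is bijective on $R_{<n}$. Define the height of $\sum_{j<n}c_ju^j\in F[u]/(u^n)$ to be $\max_j(\deg_tc_j+j)$. The height of a product is at most the sum of the heights, and $1/u^{(i)}$ has height $-q^i$ for $i\ge1$. For $j<n$ and $d\ge1$, the element
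\[
(u^j)^{(d)}(\omega_d/\omega_0)^n=\frac{(u^{(d)})^j}{(u^{(1)}\cdots u^{(d)})^n}
\]
is a nonempty product of factors $1/u^{(i)}$, so it has negative height. Hence, for $0\ne f\in R_{<n}$, the height of $\omega_0^{-n}\mu_n(f)-f$ is smaller than that of $f$. So $\mu_n$ is injective on $R_{<n}$, and bijective by comparing dimensions.

For $g\in R$, the sum defining $\mu_n(\delta_ng)$ telescopes to $u^ng\,\omega_0^n-g^{(k)}\omega_{k-1}^n$. This lies in $F[u^m]$ modulo $u^n$. Since $R_{<n}\subset J_n+\delta_nR$, the lemma follows.
\end{proof}

\subsection{The zeta extensions}

\begin{lemma}\label{lem_zeta}
For all $n\ge1$ and $d\ge0$,
\[
h_n^{(d)}\omega_d^n\equiv\sum_{a\in A_{+,d}}a(t)^{-n}\pmod{u^n}.
\]
Consequently, $M_{(n)}$ is $\infty$-transversal.
\end{lemma}

\begin{proof}
Put $\cE_d(z)=\sum_{i\ge0}c_{d,i}z^{q^i}$, where
\[
c_{d,i}=g_i^{(d)}\omega_d^{q^i}=\frac{\omega_d^{q^i}}{D_i(t)}\prod_{j=d+1}^{d+i}(t^{q^i}-\theta^{q^j})\in F[\![u^{q^{d+1}}]\!].
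\]
For $i>d$, the factor with $j=i$ is $u^{q^i}$. So $\cE_d$ can be evaluated on $F$. By \eqref{eq_Ed}, $\cE_d(a(t))\equiv E_d(a)(t)\pmod u$ for $a\in A$. For $d\ge1$, the definitions give
\[
c_{d-1,i}=(t^{q^i}-\theta^{q^d})\,c_{d,i}\quad(i\ge0),\qquad c_{d-1,i-1}^q=(t^{q^i}-t)\,c_{d,i}\quad(i\ge1).
\]
Therefore
\begin{equation}\label{eq_cE}
u^{(d)}\cE_d(z)=\cE_{d-1}(z)-\cE_{d-1}(z)^q\qquad(d\ge1).
\end{equation}

Let $a\in A_{+,d}$. For $d'>d$, the series $\cE_{d'}(a(t))$ vanishes modulo $u$, so its $u$-adic valuation is at least $q^{d'+1}$. By \eqref{eq_cE}, this valuation is the same for all $d'>d$. Hence $\cE_{d+1}(a(t))=0$. By \eqref{eq_cE} again, $\cE_d(a(t))$ lies in $\bbF_q$, so it equals $1$.

Let $\Pi(z)=\prod_{a\in A_{+,d}}(z-a(t))\in F[z]$. Divide $1-\cE_d(z)$ by $\Pi(z)$ term by term; the quotient and remainder converge $u$-adically. The remainder has degree $<q^d$ and vanishes at every root of $\Pi$, so it is zero. Thus $1-\cE_d=\Pi H$ with $H\in F[\![u]\!][\![z]\!]$ and $H(0)=1/\Pi(0)$. For $j\ge1$, the coefficient of $z^j$ in $H$ involves only the $c_{d,i}$ with $q^i\ge j+q^d$, so it is divisible by $u^j$. Hence $H$ is an invertible power series in $uz$, and the coefficient of $z^{n-1}$ in $H'/H$ is divisible by $u^n$. By \eqref{def_h} and logarithmic differentiation,
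\[
\sum_{n\ge1}h_n^{(d)}\omega_d^nz^{n-1}=\frac{\omega_d}{1-\cE_d(z)}=\sum_{a\in A_{+,d}}\frac1{a(t)-z}-\frac{H'(z)}{H(z)} .
\]
This proves the congruence. For $M_{(n)}$, the only off-diagonal entry of $\Theta^-$ is $\mu_n(h_n)$, which therefore lies in $F$ for every $k$. Lemma \ref{lem_Theta} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
First let $m$ be finite. We can form $\Theta^-$, degree by degree, for the universal element $U=1+\sum_{x\in\cX}f_x\xi_x$ with coefficients in $\cA$. Write $\Theta^-_n=\sum_{j<n}\vartheta_{n,j}u^j$ with $\vartheta_{n,j}\in\cA_n$. Let $I_m$ be the two-sided ideal generated by the $\vartheta_{n,j}$ with $m\nmid j$. By Lemma \ref{lem_Theta}, $M(V)$ is $m$-transversal if and only if $I_mV=0$. In particular, the graded ideal $I_m$ does not depend on $k$.

Modulo $\cA_{>0}\cA_{>0}$, we have $\Theta_n^-\equiv\sum_{n_x=n}\mu_n(f_x)\xi_x$. By Lemma \ref{lem_mu}, the $n-\lceil n/m\rceil$ elements $\vartheta_{n,j}$ with $m\nmid j$ are linearly independent modulo $\cA_{>0}\cA_{>0}$. So they are part of a homogeneous system of free generators of $\cA$. Since $\cA$ has $n-\epsilon_n$ generators of degree $n$, the algebra $\cA/I_m$ is free with $\lceil n/m\rceil-\epsilon_n$ generators of degree $n$.

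For $m\le m'$, we may use the same $k$ for both. This shows that $I_m\subset I_{m'}$, with equality in degrees at most $m$. Hence the same conclusion holds for $I_\infty=\bigcup_mI_m$. By Corollary \ref{cor_equiv}, $\MT_m(A)$ is the category of finite-dimensional graded $\cA/I_m$-modules for every $m$. An extension of $\one$ by $\one(n)$ amounts to one scalar for each generator of degree $n$, which gives the dimension of $\Ext^1$.

Suppose that $q-1\nmid n$. Then $\tpi^n\notin K_\infty$, while $\zeta_A(n)\in K_\infty\setminus K$ by Yu \cite{Yu}. So $\zeta_A(n)\notin K+K\tpi^n$, and $M_{(n)}$ does not split. By Lemma \ref{lem_zeta}, it spans the one-dimensional space $\Ext^1_{\MT_\infty(A)}(\one,\one(n))$.

It remains to count periods. Let $\cW_{m,n}$ be the $K$-space of the numbers
\[
\sum_{\wt(\bx)=n}\phi(\xi_\bx)|_{t=\theta}\,\Li(\bx),
\]
where $\bx$ runs over the words in $\cX$ and $\phi$ is an $F$-linear form on $(\cA/I_m)_n$. By \eqref{eq_per} and Theorem \ref{thm_indep},
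\[
\cP_m=\bigoplus_{j\in\bbZ}\bigoplus_{n\ge0}\tpi^j\,\cW_{m,n},\qquad \dim_K\cW_{m,n}=\dim_F(\cA/I_m)_n .
\]
By Lemmas \ref{lem_q} and \ref{lem_LtoZ}(a), $\cW_{q,n}\subset\cZ_n$. Therefore
\[
\bigoplus_{j\ge0}\tpi^{(q-1)j}\,\cW_{q,\,w-(q-1)j}\subset\cZ_w .
\]
The two sides have the same dimension, by \eqref{eq_Todd} and Theorem \ref{thm_dim}, so they are equal. Since $\cW_{\infty,n}\subset\cW_{q,n}$, it follows that $\cZ_w\cap\cP_\infty=\bigoplus_{j\ge0}\tpi^{(q-1)j}\cW_{\infty,\,w-(q-1)j}$. The generating function of these dimensions is
\[
\frac1{1-X^{q-1}}\cdot\frac1{1-\sum_{q-1\nmid n}X^n}=\frac1{1-X-\cdots-X^{q-1}}.\qedhere
\]
\end{proof}

\end{document}
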